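\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\title{The Exact Cost of Lopsided Set Disjointness,\\ and New Bounds for Reachability Oracles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\eps}{\varepsilon}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\HH}{H}

\begin{document}
\maketitle

\begin{abstract}
We determine the randomized communication complexity of lopsided set disjointness, the problem from which P\v{a}tra\c{s}cu derived many of the known cell-probe lower bounds. Suppose Alice holds $N$ elements of a universe of size $NB$, Bob may send $b\ge N$ bits, and the error is $\eps$. Then Alice needs about $\frac{1-2\eps}{1-\eps}N\lg\frac{NB}{b}$ bits. Our full formula is accurate to $O(1)$ bits per element for all values of the four parameters. Earlier bounds left a polynomial gap in Bob's communication.

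For reachability oracles in sparse directed graphs, we prove:
\begin{itemize}
\item an $\Omega(\lg n)$ lower bound on the query time for linear space, even with two-sided error. The previous bound was $\Omega(\lg n/\lg\lg n)$.
\item an upper bound of $K^{O(\lg K)}$ on the query time for space $O(n^2/K)$.
\item that truly subquadratic space and truly sublinear query time can be achieved together. This disproves the strongest form of the conjectured hardness of the problem.
\end{itemize}
\end{abstract}

\section{Introduction}

In the cell-probe model, a static data structure is a table of $S$ cells of $w$ bits, and a query is charged only for the number $t$ of cells that it reads. P\v{a}tra\c{s}cu~\cite{Pat11} showed that many lower bounds in this model follow from one communication problem, \emph{lopsided set disjointness} (LSD). One branch of his reductions leads to partial match and near-neighbor search. Another passes through reachability in butterfly graphs, and leads to 2D stabbing, 4D range reporting and dynamic marked ancestor.

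Some of the gaps in that work have since been closed. Larsen, Starup and Steensgaard~\cite{LSS21} removed the $\lg\lg n$ loss for marked ancestor. Nekrich~\cite{Nek21} matched the bound for 4D range reporting, using space $n\lg^{O(1)}n$. Two gaps remained at the top of the chain of reductions.

\paragraph{Set disjointness.}
The randomized trade-off between the two players was known only up to a constant in an exponent. Given Alice's budget, Bob's communication was undetermined by a polynomial factor.

\paragraph{Reachability.}
For linear space, the lower bound stayed at $\Omega(\lg n/\lg\lg n)$, which is all that butterflies can give. The problem was conjectured to be far harder, with no useful solution between storing all answers and searching the whole graph.

\medskip
We close the first gap, and narrow the second from both sides.

\subsection{New Results for Reachability}

A \emph{sparse graph} is a directed graph with $n$ vertices and at most $n$ edges. (Graphs with $O(n)$ edges are covered by adding isolated vertices.) We write $u\leadsto v$ if there is a path, possibly empty, from $u$ to $v$. A reachability oracle decides this relation.

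\paragraph{A logarithmic lower bound.}
The bound of \cite[Theorem~2]{Pat11} is $t=\Omega(\lg n/\lg\frac{Sw}{n})$, and Wang and Yin~\cite{WY14} proved the same bound for certificates. A subgraph of a butterfly carries one bit per edge, while a general sparse graph carries $\Theta(\lg n)$. In \S\ref{sec:lb}, we make use of these extra bits:

\begin{theorem}\label{thm:lb}
Consider a randomized reachability oracle for sparse graphs, with $S$ cells of $w\le n$ bits, that answers each query correctly with probability at least $2/3$. Its query time is
\[
t=\Omega\left(\lg n\Big/\lg\Big(2+\frac{Sw}{n\lg n}\Big)\right).
\]
This holds even for acyclic graphs with four layers.
\end{theorem}

For $S=O(n)$ and $w=O(\lg n)$, we get $t=\Omega(\lg n)$. Bounds of this strength were known for polynomial evaluation~\cite{Lar12} and for deterministic approximate near neighbor~\cite{WY14}. To our knowledge, nothing higher is known for any explicit static problem with linear space and polynomially many queries.

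\paragraph{Fast queries below quadratic space.}
P\v{a}tra\c{s}cu~\cite{Pat11} asked for an efficient oracle that uses less than $n^2$ space. For paths of at most $d$ edges, where $d$ is fixed, Goldstein, Kopelowitz, Lewenstein and Porat~\cite{GKLP17} obtained $S\cdot t^{2/(d-1)}=O(n^2)$. They conjectured that this is optimal, and that for unbounded $d$ one must either use nearly quadratic space or search the graph. Their trade-off has been improved for small $d$~\cite{ZDK23}. In \S\ref{sec:square}, we give an oracle that also works for unbounded $d$. All our upper bounds are deterministic and worst-case, with $w=\Theta(\lg n)$.

\begin{theorem}\label{thm:square}
For every $2\le K\le n$, sparse graphs have a reachability oracle on the word RAM with space $O(n^2/K)$ and query time $K^{O(\lg K)}$. If all finite distances are at most $d\ge2$, the query time is $K^{O(\lg\min\{K,d\})}$.
\end{theorem}

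For example, query time $2^{O((\lg\lg n)^4)}$ suffices to save more than any polylogarithmic factor in space. For paths of at most $d$ edges, we apply the theorem to $d+1$ layered copies of the graph and get $S\cdot t^{\Omega(1/\lg d)}=O(n^2)$. The dependence on $d$ is exponentially better than conjectured.

\paragraph{Polynomial savings in both resources.}
For unbounded $d$, Theorem~\ref{thm:square} stops being useful at $K=2^{\Theta(\sqrt{\lg n})}$. A different oracle, given in \S\ref{sec:landmarks}, saves polynomial factors.

\begin{theorem}\label{thm:poly}
For every $1\le t\le n$, sparse graphs have a cell-probe reachability oracle with query time $O(t)$ and space $O(n^3\lg n/t^{4/3})$. On the word RAM, they have an oracle with query time $O(n^{0.88})$ and space $n^{2-\Omega(1)}$.
\end{theorem}

Thus, $n^{3/4+\eta}$ probes allow truly subquadratic space, for any fixed $\eta>0$. The cell-probe result is elementary. The RAM result uses the recent data structure of Alman and Vassilevska Williams~\cite{AV26} for thin matrix products.

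\subsection{The Complexity of Set Disjointness}

In LSD, Alice holds a set of $N$ elements of $[NB]$, Bob holds an arbitrary subset of $[NB]$, and they must decide whether the sets are disjoint. Protocols use public coins, and the answer is determined by the coins and the transcript. Communication and error are measured in the worst case.

Miltersen et al.~\cite{MNSW98} gave a deterministic lower bound, and Andoni, Indyk and P\v{a}tra\c{s}cu~\cite{AIP06} gave a randomized one for large universes. The general bound is \cite[Theorem~4]{Pat11}: if Alice sends fewer than $\delta N\lg B$ bits, Bob must send $NB^{1-O(\delta)}$. That proof gives the exponent $1-1799\delta$, for error $1/9999$. Other information-theoretic treatments appear in \cite{DKS12,NR15}. As far as we know, none of them determines the exponent.

Let $A_\eps(N,B,b)$ be the least number of bits that Alice must send if Bob sends at most $b$ bits and the error is at most $\eps$. Our main theorem is the following.

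\begin{theorem}\label{thm:lsd}
Let $0\le\eps<\frac12$ and $1\le b\le NB$. Define
\[
p=\frac{1-2\eps}{1-\eps},\qquad \Lambda=\frac{NB}{\max\{b,N\}},
\]
and write $pN=r+g$, where $r$ is an integer and $0<g\le1$. Then
\[
A_\eps(N,B,b)=r\lg\Lambda+\lg(1+g^2\Lambda)\pm O(N).
\]
The hidden constant is absolute.
\end{theorem}

In words, the best protocol tests a random $p$ fraction of Alice's elements, at $\lg\Lambda$ bits each. The second term is the price of a fractional element. Since $\Lambda^g\le2\cosh(g\ln\Lambda)\le2+g^2\Lambda$, the theorem implies
\[
pN\lg\Lambda-O(N)\;\le\;A_\eps(N,B,b)\;\le\;\lceil pN\rceil\lg\Lambda+O(N).
\]
Solving for $b$ gives the sharp form of P\v{a}tra\c{s}cu's bound.

\begin{corollary}
Fix $\eps<\frac12$ and $0<\delta<p$, and let $B$ be large enough. If Alice sends at most $\delta N\lg B$ bits, then Bob must send $\Omega(NB^{1-\delta/p})$ bits. For $N\ge\lg B$, this is tight up to a constant factor.
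\end{corollary}

For error $1/3$, the answer is therefore $\Theta(NB^{1-2\delta})$.

\paragraph{Organization.}
Sections \ref{sec:lb}, \ref{sec:square} and \ref{sec:landmarks} prove the three theorems on reachability. Section~\ref{sec:lsd} proves Theorem~\ref{thm:lsd}. The four sections are independent, and each has its own notation.

\section{A Logarithmic Bound for Reachability}\label{sec:lb}

We use cell sampling~\cite{PTW10,Lar12}. A small sample of the memory answers only a tiny fraction of the queries, so those answers might all be wrong. We handle this by comparing two query distributions on the same sample.

\subsection{The Hard Graphs}

Assume $n$ is large, and take a prime $q=\Theta(n^{1/4})$ with $3q^4\le n$. Let $\gamma=\{(\tau,\tau^2,\tau^3):\tau\in\F_q\}$. The graph has four layers, each a copy of $\F_q^3$, and is padded with isolated vertices. For every $c\in\gamma$, there are edges $u\to u+c$ from layer 1 to layer 2, and edges $v+c\to v$ from layer 3 to layer 4.

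An edge from layer 2 to layer 3 is an element of $U=\F_q^3\times\F_q^3$. The database is a list $x_1,\dots,x_m$ of $m=\lfloor q^4/10\rfloor$ such edges, chosen uniformly and independently. Put $\Gamma=\gamma\times\gamma$. A query $z=(u,v)\in U$, from layer 1 to layer 4, is reachable exactly when some $x_i$ lies in $z+\Gamma$.

Weil's bound~\cite{Wei48} states that $|\sum_{\tau\in\F_q}e^{2\pi\mathrm{i}f(\tau)/q}|\le(\deg f-1)\sqrt q$ for any polynomial $f$ with $1\le\deg f<q$. Hence, the average of a nontrivial character of $U$ over $\Gamma$ has modulus at most $2/\sqrt q$.

\begin{lemma}\label{lem:mix}
Let $\rho$ be a distribution on $U$ with entropy $\HH(\rho)\ge\lg|U|-\frac1{40}\lg q$. For every $Q\subseteq U$,
\[
\Pr_{x\sim\rho,\;c\in\Gamma}[x-c\in Q]\;\ge\;0.9\,\frac{|Q|}{|U|}-2q^{-1/4}.
\]
\end{lemma}

\begin{proof}
Let $L=\{x:\rho(x)>\sqrt q/|U|\}$. Since $|L|\le|U|/\sqrt q$, we have $\HH(\rho)\le1+\lg|U|-\frac12\rho(L)\lg q$. So $\rho(L)\le0.1$ for large $q$.

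Define $h(x)=|U|\rho(x)$ outside $L$, and $h(x)=0$ on $L$. Under the uniform measure on $U$, we have $\E[h]\ge0.9$ and $\|h\|_2\le q^{1/4}$. The probability in the lemma is at least $\E_{x\in U,c\in\Gamma}[h(x)\one_Q(x-c)]$. Expand this in characters. The trivial character contributes $\E[h]\cdot|Q|/|U|$. By Cauchy--Schwarz and Parseval, the others contribute at most $\frac2{\sqrt q}\|h\|_2\|\one_Q\|_2\le2q^{-1/4}$ in absolute value.
\end{proof}

\subsection{Sampling the Cells}

A \emph{null} query is uniform in $U$. A \emph{planted} query is $x_i-c$, for uniform $i\in[m]$ and $c\in\Gamma$. Let $\alpha_0$ and $\alpha_1$ be the respective probabilities that the oracle answers ``unreachable.''

A null query is reachable with probability at most $m|\Gamma|/|U|\le0.1$, so $\alpha_0\ge0.6$. A planted query is always reachable, so $\alpha_1\le1/3$. By averaging, we can fix all the coins of the oracle so that
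\begin{equation}\label{eq:gap}
0.9\,\alpha_0-\alpha_1\ge1/5.
\end{equation}

Let $k=\lfloor m\lg q/(80w)\rfloor$. Since $w\le n$, we have $k=\Theta(n\lg n/w)=\Omega(\lg n)$, so we may assume $t\le k/2$. By padding, we may also assume that $S\ge k$ and that every query reads exactly $t$ distinct cells. Choose a uniform set $C$ of $k$ cells. For any database and query, the probability that all probes fall in $C$ is the same number
\[
\theta=\binom kt\Big/\binom St\ge\Big(\frac k{2S}\Big)^t.
\]

Fix $C$, and divide the databases into classes according to the contents of these cells. There are at most $2^{kw}\le q^{m/80}$ classes. Those of probability below $q^{-m/40}$ have total probability at most $q^{-m/80}\le q^{-1/4}$.

Condition on any other class, and let $\rho$ be the distribution of $x_i$ for uniform $i$. By concavity and subadditivity,
\[
\HH(\rho)\ge\tfrac1m\HH(x_1,\dots,x_m)\ge\lg|U|-\tfrac1{40}\lg q.
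\]
Let $Q$ be the set of queries that probe only $C$ and answer ``unreachable.'' This set is the same for all databases in the class. So Lemma~\ref{lem:mix} compares the probabilities that a planted and a null query lie in $Q$. Averaging over all classes and over $C$, we obtain
\[
\theta\alpha_1\ge0.9\,\theta\alpha_0-3q^{-1/4}.
\]
By \eqref{eq:gap}, $\theta\le15q^{-1/4}$. Thus $t\lg\frac{2S}k\ge\frac14\lg q-4$, which proves Theorem~\ref{thm:lb}.

\section{Pruning and Squaring}\label{sec:square}

We now prove Theorem~\ref{thm:square}. The oracle stores the graph $G$, and some advice for each target $v$. Fix $v$ and an integer $K\ge2$. Call a vertex \emph{good} if it reaches $v$, and \emph{bad} otherwise. A graph on the same vertices is \emph{sound} if each of its edges $(x,y)$ satisfies $x\leadsto y$ in $G$.

Squaring a sound graph halves the lengths of paths, but it squares the degrees. We show that a little advice brings the degrees back down.

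\subsection{Pruning a Graph}

The following greedy covering is in the spirit of Larsen and Williams~\cite{LW17}. We apply it in both directions at once.

Suppose that some vertices of a sound graph $H$ are marked. A vertex is \emph{dead} if it has a marked bad in-neighbor, and \emph{alive} if it has a marked good out-neighbor. By soundness, dead vertices are bad and alive vertices are good. Define:
\begin{description}
\item[$P$:] the vertices that are alive, or have at least $K$ out-neighbors that are not dead.
\item[$Q$:] the vertices that are dead, or have at least $K$ in-neighbors that are not alive.
\item[$H^-$:] the graph formed by the edges $(x,y)$ of $H$ with $x\notin P$ and $y\notin Q$.
\end{description}

\begin{lemma}\label{lem:prune}
One can mark at most $n/K$ vertices so that all of $P$ is good, all of $Q$ is bad, and all in-degrees and out-degrees of $H^-$ are below $K$.
\end{lemma}

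\begin{proof}
While some bad vertex has at least $K$ out-neighbors that are not dead, mark it. While some good vertex has at least $K$ in-neighbors that are not alive, mark it. Each mark creates $K$ new dead or alive vertices, so there are at most $n/K$ marks. When the process stops, $P$ has no bad vertex and $Q$ has no good vertex.

An edge of $H^-$ goes from a vertex outside $P$ to a vertex that is not dead, so out-degrees are below $K$. The argument for in-degrees is symmetric.
\end{proof}

In particular, an edge between two good vertices survives in $H^-$ unless its tail lies in $P$.

\subsection{The Oracle}

For a good vertex $x\ne v$, let $f(x)$ be the next vertex on a shortest path to $v$, and put $f(v)=v$. Group the good vertices by their distance to $v$ modulo $K$. Let $F$ consist of $v$ and the smallest of these $K$ groups. Then $|F|\le1+n/K$, and every good $x$ has $f^i(x)\in F$ for some $0\le i\le\min\{K,d\}$. (One can always take $d=n$.)

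Call a vertex \emph{heavy} if its total degree in $G$ exceeds $K$, and \emph{light} otherwise. At most $2n/K$ vertices are heavy. We define sound graphs $H_j$, and sets $W_j$ of good vertices, for $j\le J=\lceil\lg\min\{K,d\}\rceil$.
\begin{itemize}
\item $H_0$ is the subgraph induced by the light vertices, with a loop added at each of them. The set $W_0$ contains the heavy good vertices and their light in-neighbors in $G$.
\item Apply Lemma~\ref{lem:prune} to $H_j$, obtaining $P_j$, $Q_j$ and $H_j^-$. The edges of $H_{j+1}$ are the pairs joined by a walk of length two in $H_j^-$. A vertex is in $W_{j+1}$ if it, or one of its out-neighbors in $H_j^-$, lies in $W_j\cup P_j$.
\end{itemize}

\begin{claim}
If $x$ is good and $x\notin W_j$, then $(x,f^i(x))$ is an edge of $H_j$ for all $0\le i\le2^j$.
\end{claim}

\begin{proof}
For $j=0$, both $x$ and $f(x)$ are light, so the claim holds. Now let $x\notin W_{j+1}$ be good, and write $i=i_1+i_2$ with $0\le i_1,i_2\le2^j$. Put $y=f^{i_1}(x)$. Since $x\notin W_j\cup P_j$, the edge $(x,y)$ is in $H_j$ and survives in $H_j^-$. Then $y\notin W_j\cup P_j$, by the definition of $W_{j+1}$. So $(y,f^{i_2}(y))$ is also in $H_j^-$.
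\end{proof}

It follows that $u\leadsto v$ if and only if $u\in W_J$ or $u$ has an out-neighbor in $H_J$ that lies in $F$. The query evaluates this condition.

\paragraph{Space.}
For each $v$, we store $F$, the heavy vertices, and the marked vertices of every round, each labeled good or bad. Perfect hashing~\cite{FKS84} gives constant-time lookups in total space $O(n+n^2\lg K/K)$. The graphs $H_j$ are not stored.

\paragraph{Time.}
An \emph{operation at level $j$} lists the in-neighbors or out-neighbors of a vertex in $H_j$, or tests membership in $W_j$. At level $0$, it takes time $O(K)$. All degrees of $H_j$ are at most $K^2$. Deciding whether a vertex is dead or alive takes $O(1)$ operations at level $j$, so membership in $P_j$ or $Q_j$ takes $O(K^2)$. Listing neighbors in $H_j^-$ then takes $O(K^4)$.

Hence, an operation at level $j+1$ takes $O(K^5)$ operations at level $j$, plus $K^{O(1)}$ other steps. The query time is $K^{O(J)}$. Running the construction with $K^2$ in place of $K$ absorbs the factor $\lg K$ in the space, and proves Theorem~\ref{thm:square}.

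\section{Searching with Landmarks}\label{sec:landmarks}

Choose $k\le n$ \emph{landmark} vertices $\ell_1,\dots,\ell_k$, and let $\sigma(x)=\{i:\ell_i\leadsto x\}$. Say that $x$ is \emph{viable} for $v$ if $\sigma(x)\subseteq\sigma(v)$. Every vertex that reaches $v$ is viable for $v$, so a search may ignore the others. Rules of this kind are familiar heuristics~\cite{GH05,SZWY17}.

We will see that a typical unsuccessful search shrinks by a factor of about $k$. A direct test of viability costs $k$, which cancels the gain, so we will also need a faster test.

\subsection{From Tests to Oracles}

A \emph{tester} is a data structure that spends time $t_0$ on a target $v$. After that, it decides whether any given $y$ is viable for $v$, at a cost $c(y,v)\ge1$. Its \emph{mean cost} $\bar c$ is the average of $c(y,v)$ when $v$ is uniform and $y$ is independent, with probability proportional to $1+\mathrm{indeg}(y)$.

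\begin{lemma}\label{lem:search}
The landmarks can be chosen so that the following holds. For every $\tau\ge1$, a tester with space $S_0$ yields an oracle with query time $O(t_0+\tau)$ and space
\[
O\Big(n+S_0+\frac{n^3\,\bar c\,\lg n}{k\tau}\Big).
\]
\end{lemma}

\begin{proof}
Let $R(x,v)=\{u:u\leadsto x,\ u\not\leadsto v\}$. Then $x$ is viable for $v$ exactly when $R(x,v)$ contains no landmark. Independent uniform landmarks miss a given set of size at least $\frac{3n\ln n}k$ with probability at most $n^{-3}$. So we can fix landmarks for which $|R(x,v)|\le\frac{3n\ln n}k$ whenever $x$ is viable for $v$.

On query $(u,v)$, test $u$ and search from it. The search expands each viable vertex that it meets once, by testing its out-neighbors. It meets $v$ if and only if $u\leadsto v$.

If $u\not\leadsto v$ and $x$ is expanded, then $x$ is viable and $u\in R(x,v)$. So, for fixed $v$, each edge is examined for at most $\frac{3n\ln n}k$ sources $u\not\leadsto v$. The total cost of the searches for all unreachable pairs is therefore at most
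\[
\frac{3n\ln n}k\sum_{v,y}\big(1+\mathrm{indeg}(y)\big)\,c(y,v)\;\le\;\frac{6n^3\,\bar c\,\ln n}k,
\]
where the term $1$ pays for testing the source.

Store in a hash table the unreachable pairs whose search costs more than $\tau$. There are at most $6n^3\bar c\ln n/(k\tau)$ of them. A query runs the search with budget $\tau$. If the search finishes, we know the answer. Otherwise, $u\leadsto v$ exactly when the pair is absent from the table.
\end{proof}

On the RAM, we keep the visited vertices in a balanced tree, which adds $O(\lg n)$ to each $c(y,v)$.

\subsection{Testing in the Cell-Probe Model}

Let $k=h^2$. The idea is that a few sample targets reveal most of what a test would read. It goes back to the disjointness protocol of Babai, Frankl and Simon~\cite{BFS86} for product distributions; see also~\cite{LW17}. Define
\[
\phi(y,v)=\min\big(\sigma(y)\setminus\sigma(v)\big),\qquad
Z(y,v)=\{i\in[k]\setminus\sigma(v):i<\phi(y,v)\},
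\]
where $\min\emptyset=k+1$. Note that $Z(y,v)$ is disjoint from $\sigma(y)$.

Choose sample targets $v_1,\dots,v_h$. We store every $\sigma(y)$ as a bit vector, and every $\phi(y,v_j)$, in space $O(nh^2)$. Given $v$, the tester reads $\sigma(v),\sigma(v_1),\dots,\sigma(v_h)$, so $t_0=O(h^3)$.

To test $y$, it reads the $h$ values $\phi(y,v_j)$, from which it knows $Z^*=\bigcup_jZ(y,v_j)$. It then goes through the indices outside $\sigma(v)\cup Z^*$ in increasing order, and probes whether each lies in $\sigma(y)$. It stops at the first one that does. The vertex is viable exactly when there is none. The cost is $O(h+|Z(y,v)\setminus Z^*|)$.

Fix $y$, and let $v,v_1,\dots,v_h$ be independent and uniform. For each of these $h+1$ targets, consider the indices that lie in its set $Z(y,\cdot)$ and in none of the other $h$. These are disjoint subsets of $[k]$ with the same expected size. So $\E|Z(y,v)\setminus Z^*|\le k/(h+1)<h$. By averaging, some choice of sample targets has $\bar c=O(h)$.

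Apply Lemma~\ref{lem:search} with $h=\lfloor t^{1/3}\rfloor$ and $\tau=h^3$. The space is $O(nh^2+n^3\lg n/h^4)$, and the second term dominates because $t\le n$. This proves the first half of Theorem~\ref{thm:poly}.

\subsection{Testing on the RAM}

We use the following result \cite[Theorem~3]{AV26}. For all $\xi<0.1204$ and $\eta>0$, there is a $\gamma>0$ with this property. If $k\le n^\xi$, then matrices $X\in\mathbb Z^{n\times k}$ and $Y\in\mathbb Z^{k\times n}$ with polynomially bounded entries can be preprocessed deterministically in time $O(n^2/k^\gamma)$. Afterwards, any entry of $XY$ can be computed in time $O(k^\eta)$.

Let $X[y,i]$ indicate $i\in\sigma(y)$, and let $Y[i,v]$ indicate $i\notin\sigma(v)$. Then $y$ is viable for $v$ exactly when $(XY)[y,v]=0$. Take $k=\lfloor n^{0.1203}\rfloor$ and $\eta=0.001$. The space of this tester is bounded by its preprocessing time, which is $n^{2-\Omega(1)}$, and $\bar c=O(n^{0.0002})$. With $\tau=n^{0.88}$, the last term in Lemma~\ref{lem:search} is $O(n^{1.9999}\lg n)$. This completes the proof of Theorem~\ref{thm:poly}.

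\section{Proof of the LSD Bounds}\label{sec:lsd}

We prove the lower bound of Theorem~\ref{thm:lsd} first, and give the matching protocol in \S\ref{sec:protocol}.

\subsection{The Hard Inputs}

Divide the universe into $N$ blocks of size $B$. Alice has one element per block, given by $x\in[B]^N$. Bob has $y=(y_1,\dots,y_N)$, where $y_j\in\{0,1\}^B$ describes his set in block $j$. Block $j$ is \emph{clean} if $y_j(x_j)=0$.

Let $\calD_0$ be the set of inputs in which all blocks are clean. Let $\calD_j$ be the set in which $j$ is the only block that is not clean. Each of these sets has size $B^N2^{N(B-1)}$, and carries the uniform distribution. Expectations over inputs are taken on $\calD_0$.

The next lemma measures, by a number $\Delta_j$, how far a protocol has checked block $j$. It says that checking any $s$ blocks together costs Alice about $s\lg\Lambda$ bits.

\begin{lemma}\label{lem:main}
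Consider a deterministic protocol with transcript $\pi$, in which Alice sends at most $a$ bits and Bob at most $b$. There are functions $\Delta_1,\dots,\Delta_N:\calD_0\to[0,1]$ such that, for every set $\Pi$ of transcripts, every $j\in[N]$ and every nonempty $J\subseteq[N]$,
\begin{align}
\Pr_{\calD_0}[\pi\in\Pi]-\Pr_{\calD_j}[\pi\in\Pi]&\;\le\;\E[\one_{\pi\in\Pi}\,\Delta_j],\label{eq:check}\\
\Big(\E\prod_{j\in J}\Delta_j\Big)^2&\;\le\;2^{a+9N}\Lambda^{-|J|}.\label{eq:moment}
\end{align}
\end{lemma}

Let us deduce the lower bound. Take a protocol with error $\eps$, and say that it \emph{accepts} when it answers ``disjoint.'' Let $\alpha\ge1-\eps>\frac12$ be its acceptance probability on $\calD_0$. On each $\calD_j$, it accepts with probability at most $\eps=(1-p)(1-\eps)\le(1-p)\alpha$. Apply \eqref{eq:check} for each outcome of the coins, with $\Pi$ the accepting transcripts. Averaging over the coins and summing over $j$ gives
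\[
pN\alpha\le\E\Big[\one_{\text{accept}}\sum_j\Delta_j\Big].
\]

For every integer $1\le s\le N$, we have
\[
\sum_j\Delta_j\;\le\;s-1+\sum_{|J|=s}\prod_{j\in J}\Delta_j.
\]
Indeed, both sides are multilinear, so it suffices to check $\{0,1\}^N$. At a point with $i$ ones, the inequality reads $i\le s-1+\binom is$. Combining this with \eqref{eq:moment}, we get
\[
(pN-s+1)\,\alpha\le2^N\big(2^{a+9N}\Lambda^{-s}\big)^{1/2}.
\]
Whenever $pN-s+1>0$, it follows that
\[
a\ge s\lg\Lambda+2\lg(pN-s+1)-13N.
\]
The choice $s=r+1$ gives $a\ge r\lg\Lambda+\lg(g^2\Lambda)-13N$. The choice $s=r$ gives $a\ge r\lg\Lambda-13N$, which also holds trivially when $r=0$. Since $\lg(1+g^2\Lambda)\le1+\max\{0,\lg(g^2\Lambda)\}$, the lower bound of Theorem~\ref{thm:lsd} follows.

\subsection{Isolating a Block}

We begin the proof of Lemma~\ref{lem:main} with a single block. For a nonempty $Z\subseteq\{0,1\}^B$, let $n_0(i)$ and $n_1(i)$ count the strings in $Z$ whose $i$th bit is $0$ and $1$, respectively. Define
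\[
\Delta_Z(i)=\max\Big\{0,\;1-\frac{n_1(i)}{n_0(i)}\Big\},\qquad\kappa(Z)=1+B-\lg|Z|,
\]
with $\Delta_Z(i)=0$ if $n_0(i)=0$. The next claim is a form of Chang's inequality, with the entropy proof of~\cite{IMR14}.

\begin{claim}\label{cl:chang}
$\sum_{i\in[B]}\Delta_Z(i)^2\le6\,\kappa(Z)$.
\end{claim}

\begin{proof}
Let $\beta_i=(n_0(i)-n_1(i))/|Z|$. If $\Delta_Z(i)>0$, then $n_0(i)\ge|Z|/2$. So $\Delta_Z(i)\le2|\beta_i|$ for all $i$. The $i$th bit of a uniform string in $Z$ has entropy at most $1-\beta_i^2/(2\ln2)$. By subadditivity, $\sum_i\beta_i^2\le2\ln2\cdot(B-\lg|Z|)$. Finally, $8\ln2<6$.
\end{proof}

The inputs with transcript $\pi$ form a rectangle $X_\pi\times Y_\pi$. Fix $j$. The \emph{context} of an input in $\calD_0\cup\calD_j$ is $c=(\pi,x_{<j},y_{>j})$. Fixing one player's input in every other block is the usual way to make the players independent \cite{Raz92,BJKS04,RY20}. For a context $c$, define:
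\begin{description}
\item[$f_c(i)$:] the number of $x'_{>j}$ such that $(x_{<j},i,x'_{>j})\in X_\pi$ and the blocks after $j$ are clean against $y_{>j}$.
\item[$L_c(z)$:] the list, in lexicographic order, of all $y'_{<j}$ such that $(y'_{<j},z,y_{>j})\in Y_\pi$ and the blocks before $j$ are clean against $x_{<j}$.
\end{description}
Claim~\ref{cl:chang} concerns a set of strings, but here each $z$ has a weight $|L_c(z)|$. We therefore slice the weights into layers. The \emph{layer} $\theta$ of an input is the position of $y_{<j}$ in $L_c(y_j)$. Put
\[
Z_{c,\theta}=\{z:|L_c(z)|\ge\theta\}.
\]
For an input with context $c$ and layer $\theta$, define
\[
Z_j=Z_{c,\theta},\qquad\Delta_j=\Delta_{Z_j}(x_j),\qquad\kappa_j=\kappa(Z_j).
\]
The set $Z_j$ contains $y_j$, and it is determined by $(\pi,x_{<j},y)$.

We can now prove \eqref{eq:check}. Count the inputs in $\calD_0\cup\calD_j$ with context $c$, layer $\theta$, $x_j=i$ and $y_j=z$. There are $f_c(i)$ of them if $z\in Z_{c,\theta}$, and none otherwise. So, for given $(c,\theta,i)$, there are $f_c(i)n_0(i)$ inputs in $\calD_0$ and $f_c(i)n_1(i)$ in $\calD_j$, where $n_0$ and $n_1$ refer to $Z_{c,\theta}$. The difference is at most $f_c(i)n_0(i)\Delta_{Z_{c,\theta}}(i)$, which is the sum of $\Delta_j$ over these inputs in $\calD_0$. Summing over all $(c,\theta,i)$ with $\pi\in\Pi$, and dividing by $|\calD_0|=|\calD_j|$, gives \eqref{eq:check}.

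\subsection{Counting over All Blocks}

Fix $J$, and let $s=|J|$. By Cauchy--Schwarz,
\begin{equation}\label{eq:cs}
\Big(\E\prod_{j\in J}\Delta_j\Big)^2\le\E\Big[\prod_{j\in J}\frac{\Delta_j^2}{\kappa_j}\Big]\cdot\E\Big[\prod_{j\in J}\kappa_j\Big].
\end{equation}
Alice's communication bounds the first factor, and Bob's bounds the second.

\begin{claim}\label{cl:alice}
$\E\prod_{j\in J}(\Delta_j^2/\kappa_j)\le2^{a+N}(6/B)^s$.
\end{claim}

\begin{proof}
Fix $y$ and $\pi$, and sum the product over all $x$ for which $(x,y)$ lies in $\calD_0$ and has transcript $\pi$. The set $Z_j$ now depends only on $x_{<j}$. So we can sum out $x_N,x_{N-1},\dots,x_1$ in this order. A coordinate in $J$ contributes a factor of at most $6$, by Claim~\ref{cl:chang}. Any other coordinate contributes at most $B$. The sum is at most $6^sB^{N-s}$.

There are $2^{NB}$ values of $y$, and each is consistent with at most $2^a$ transcripts. Dividing by $|\calD_0|=B^N2^{NB-N}$ gives the claim.
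\end{proof}

\begin{claim}\label{cl:bob}
$\E\prod_{j\in J}\kappa_j\le(4M/s)^s$, where $M=b+3N$.
\end{claim}

\begin{proof}
Let $V=\prod_{j=1}^N2^{\kappa_j/2}$. We first show that $\E[V]\le2^M$.

Fix $x$ and $\pi$. With $c=(\pi,x_{<j},y_{>j})$, let $\rho_j$ be the number of $z$ such that $|L_c(z)|\ge|L_c(y_j)|$. All these $z$ lie in $Z_j$, so $2^{\kappa_j/2}\le(2^{B+1}/\rho_j)^{1/2}$. The number $\rho_j$ depends only on $y_{\ge j}$.

For fixed $y_{>j}$, sort the values of $y_j$ by decreasing $|L_c(y_j)|$. The $i$th value has $\rho_j\ge i$, so
\[
\sum_{y_j}\big(2^{B+1}/\rho_j\big)^{1/2}\le2^{(B+1)/2}\sum_{i=1}^{2^B}i^{-1/2}\le2^{B+3/2}.
\]
Sum out $y_1,y_2,\dots,y_N$ in this order. The total of $V$ over the inputs with the given $x$ and $\pi$ is then at most $2^{N(B+3/2)}$. Each of the $B^N$ values of $x$ is consistent with at most $2^b$ transcripts. Thus $\E[V]\le2^{b+5N/2}\le2^M$.

Since $u\le2^u$ for all real $u$, we have $\kappa_j\le\frac{2M}s\,2^{s\kappa_j/(2M)}$. Therefore $\prod_{j\in J}\kappa_j\le(2M/s)^sV^{s/M}$. As $s\le M$, Jensen's inequality gives $\E[V^{s/M}]\le2^s$.
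\end{proof}

We have $M\le4NB/\Lambda$. By the two claims, the right side of \eqref{eq:cs} is at most
\[
2^{a+N}\Big(\frac{96N}{s\Lambda}\Big)^s\le2^{a+9N}\Lambda^{-s},
\]
because $96^s\le2^{7N}$ and $(N/s)^s\le\binom Ns\le2^N$. This proves \eqref{eq:moment}, and with it Lemma~\ref{lem:main}.

\subsection{The Matching Protocol}\label{sec:protocol}

We return to arbitrary inputs, and call Bob's set $T$. Assume first that $b\ge N$. Let $k=\lfloor b/N\rfloor$, so that $B/k\le2\Lambda$. Divide the universe into at most $3N\Lambda$ buckets of size at most $k$.

To \emph{test} $s\le N$ of her elements, Alice sends the multiset of their buckets, using $s\lg\Lambda+O(N)$ bits. Bob replies with the contents of these buckets, using at most $sk$ bits. Alice begins by putting her elements in random order, and ends by announcing the answer.

\paragraph{The case $g\ge\frac1{8N}$.}
Alice tests her first $r+1$ elements. She rejects if one of them is in $T$, and otherwise accepts with probability $1-\eps$. Intersecting sets are accepted with probability at most $(1-\eps)(1-p)=\eps$. The cost is as claimed, since $\lg\Lambda\le\lg(1+g^2\Lambda)+O(N)$ in this case.

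\paragraph{The case $g<\frac1{8N}$.}
Here $2\eps N\ge(1-p)N=N-r-g\ge\frac12$, so $\eps\ge\frac1{4N}$. Alice tests her first $r$ elements, and rejects if one of them is in $T$. For the next element $e$, she obtains a noisy answer from the majority random access code (see~\cite{ALMO08}).

Let $h$ be the largest odd integer not exceeding $1/(32N^2g^2)$. Pad the universe, divide it into groups of $h$ elements, and form batches of $k$ groups. There are at most $1+O(N^3g^2\Lambda)$ batches, so Alice can name the batch of $e$ with $\lg(1+g^2\Lambda)+O(N)$ bits.

Bob XORs his characteristic vector with a public random mask, and sends the majority bit of each group in the batch. In total, he sends at most $(r+1)k\le b$ bits. Alice XORs the bit for the group of $e$ with the mask bit of $e$. The result is a guess for whether $e\in T$. It is correct with probability exactly $(1+\gamma)/2$, where
\[
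\gamma=2^{1-h}\binom{h-1}{(h-1)/2}\ge\frac1{\sqrt{2h}}\ge4Ng.
\]

Let $\zeta=1$ if the guess is $e\notin T$, and $\zeta=-1$ otherwise. Alice accepts with probability $1-\eps+\frac\eps2(\zeta-\gamma)$, which lies in $[0,1]$. If $e\notin T$, this has mean $1-\eps$, so disjoint sets are handled correctly. If $e\in T$, the mean is $1-\eps-\eps\gamma\le(1-\eps)(1-g)$.

If the sets intersect, fix a common element. It is among the first $r$ with probability $r/N$, and it equals $e$ with probability $1/N$. So Alice accepts with probability at most $(1-\eps)(1-\frac{r+g}N)=\eps$.

\medskip
Finally, suppose $1\le b<N$, and use $k=1$. Alice's message now identifies the tested elements and, in the second case, the group of $e$. In that case she also appends the mask bit of $e$. Bob can then make the decision himself, and announce it with one bit. This completes the proof of Theorem~\ref{thm:lsd}.

\section{Conclusion}

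The trade-off for LSD is now known up to $O(1)$ bits per element of Alice's set. For reachability, our results leave the following questions open.

{\bf 1.} Does constant query time require nearly quadratic space? We neither prove nor refute this part of the conjecture. The lower bound is still $n^{1+\Omega(1)}$.

{\bf 2.} Can the query time in Theorem~\ref{thm:square} be reduced to $K^{O(1)}$? This would give truly subquadratic space with query time $n^\eta$, for every $\eta>0$. Under the strong set disjointness conjecture of~\cite{GKLP17}, it would be optimal up to the constant in the exponent.

{\bf 3.} Does Theorem~\ref{thm:lb} have an analogue for range reporting with linear space? Our hard graphs are not butterflies, so the geometric reductions of~\cite{Pat11} do not apply to them.

\end{document}
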